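\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\indep}{\perp\!\!\!\perp}

\begin{document}

\title{\bf\Large Large-sample theory for optimal full matching in observational studies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Optimal full matching divides a sample into small strata of treated and control units with similar covariates or scores. The strata solve a global optimization problem, so existing limit theory for matching estimators does not apply to them. This paper derives the limiting distribution of the full matching estimator of the average treatment effect, for a continuous matching variable of any fixed dimension. We show that the stratum sizes have a limit law that depends only on the dimension and the local propensity score. In dimension two and above, the main step is to prove that every nearly optimal matching agrees with the optimal one at almost all units. With one or two matching variables, the estimator is root-$n$ consistent and asymptotically normal without bias correction. Its asymptotic variance lies strictly between the semiparametric efficiency bound and the variance of single nearest-neighbor matching. The variance estimator that clusters on strata is asymptotically conservative, and we give its exact excess.
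\end{abstract}

\section{Introduction}

\subsection{Motivation and research questions}

Matching is a standard way to adjust for measured confounding. Optimal full matching places every unit in a stratum made of one treated unit and some controls, or one control and some treated units, and it minimizes the total distance within strata. Rosenbaum (1991) showed that an optimal stratification can be taken to have this form. Hansen (2004) and Hansen and Klopfer (2006) developed the design into a widely used tool. The matching variable is often a propensity score (Rosenbaum and Rubin, 1983), sometimes combined with a prognostic score (Hansen, 2008; Leacy and Stuart, 2014).

Large-sample theory is well developed for other designs. Abadie and Imbens (2006) proved asymptotic normality for nearest-neighbor matching with replacement, and Chen and Han (2024) identified its limiting variance in every dimension. Lin, Ding and Han (2023) allowed the number of matches to diverge. Abadie and Spiess (2022) treated matching without replacement when matching discrepancies are negligible, while S\"avje (2022) showed that this design can be inconsistent when the two arms have comparable sizes.

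Inference after full matching has rested on other grounds. One approach conditions on the strata and applies methods for finely stratified experiments (e.g., Fogarty, 2018; Bai et al., 2026). Hansen (2009) studied when inexact matches may be analyzed in this way. Another approach is simulation (Austin and Stuart, 2017). Neither describes how the str\hspace{0pt}ata themselves behave as the sample grows. To our knowledge, three basic questions remain open. Does the estimator have a limiting distribution? Is it efficient, or at least more precise than nearest-neighbor matching? Are the usual standard errors correct for the population effect?

The difficulty is that a stratum is not visibly determined by nearby observations. Moving one unit can start a chain of reassignments of any length. Normality of the outcome noise given the design is routine, but the conditional variance and the bias both depend on this global structure.

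\subsection{Our contributions}

This paper makes two main contributions. First, it establishes a law of large numbers for the optimal strata. In dimension two and above, this follows from what Aldous (2001) called asymptotic essential uniqueness: nearly optimal solutions nearly coincide with the optimum. Related results are known for independent edge costs, for edge covers of the complete graph (Khandwawala and Sundaresan, 2014) and for monomer--dimer ground states on lattices (Krishnan and Ray, 2024). The latter work is the closest to ours, and it also studies sensitivity along long paths of disagreement. Euclidean distances, however, cannot be perturbed one at a time. We instead insert a close treated--control pair that leaves the optimum intact but restricts its dual solutions. We then count such insertions in the manner of Burton and Keane (1989).

Second, the paper answers the three questions above. We obtain the limiting variance, compare it with the efficiency bound and with nearest-neighbor matching, and find the limit of the clustered variance estimator. A symmetry of the limiting strata also cancels the leading bias term, which gives root-$n$ inference for matching on two scores.

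\section{The full matching framework}

\subsection{Preliminaries}

We observe $n$ independent copies $(S_i,Z_i,Y_i)$ of $(S,Z,Y)$. Here $Z\in\{0,1\}$ is the treatment and $Y=Y(Z)$ is the outcome. The matching variable $S\in\mathbb R^d$ is a fixed function of baseline covariates. For example, $d=1$ for a propensity score and $d=2$ when a prognostic score is added. The target is $\tau=\E[Y(1)-Y(0)]$. Write
\[
e(s)=\Prob(Z=1\mid S=s),\quad \mu_z(s)=\E[Y\mid Z=z,S=s],\quad \sigma_z^2(s)=\mathrm{Var}(Y\mid Z=z,S=s),
\]
and $\delta(s)=\mu_1(s)-\mu_0(s)$. We use conditions of the kind imposed by Abadie and Imbens (2006).

\begin{assumption}\label{a:design}
(Design) $S$ is supported on a compact convex set $\mathcal S$ with nonempty interior. On $\mathcal S$, its density $f$ is continuous and positive, and $e$ is continuous with $0<e<1$.
\end{assumption}

\begin{assumption}\label{a:ign}
(Ignorability) $Y(z)\indep Z\mid S$ for $z\in\{0,1\}$.
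\end{assumption}

\begin{assumption}\label{a:out}
(Outcomes) On $\mathcal S$, each $\mu_z$ is continuously differentiable, each $\sigma_z^2$ is continuous and positive, and $\E[Y^4\mid Z=z,S=s]$ is bounded.
\end{assumption}

Under these assumptions, $\tau=\E[\delta(S)]$. An arm is empty with exponentially small probability, and on that event we set all statistics to zero.

\subsection{Definition of optimal strata}

Rescale the sample to $x_i=n^{1/d}S_i$ and put $\ell_{ij}=\|x_i-x_j\|$, using the Euclidean norm. An \emph{edge} is a treated--control pair. A \emph{cover} is a set $F$ of edges that touches every unit, and its length is $\ell(F)=\sum_{ij\in F}\ell_{ij}$. Let $F^*$ be a cover of minimum length, with any ties broken without using the outcomes.

No edge of $F^*$ has two endpoints of degree greater than one, since such an edge could be deleted. The components of $F^*$ are therefore stars. They are the strata of the optimal full matching. Write $j\sim i$ if $ij\in F^*$, and let $D_i$ be the degree of unit $i$. Thus $D_i$ is the number of units from the other arm in the stratum of $i$.

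\subsection{The full matching estimator}

Let $n_m$ be the size of stratum $m$, and let $\widehat\tau_m$ be its treated-minus-control difference in mean outcomes. The estimator is
\[
\widehat\tau=\sum_m\frac{n_m}{n}\widehat\tau_m=\frac1n\sum_{i=1}^n(2Z_i-1)W_iY_i,
\qquad W_i=1+\sum_{j\sim i}\frac1{D_j}.
\]
With $\epsilon_i=Y_i-\mu_{Z_i}(S_i)$, the decomposition of Abadie and Imbens (2006) becomes
\begin{equation}\label{eq:dec}
\widehat\tau-\tau=\frac1n\sum_i\{\delta(S_i)-\tau\}+\frac1n\sum_i(2Z_i-1)W_i\epsilon_i+B_n,
\end{equation}
where the bias due to inexact matching is
\[
B_n=\frac1n\sum_i\frac{2Z_i-1}{D_i}\sum_{j\sim i}\{\mu_{1-Z_i}(S_i)-\mu_{1-Z_i}(S_j)\}.
\]

\section{The limiting strata and the distribution of the estimator}

\subsection{Stability of optimal strata}

For a cover $F$, let $\exc(F)=\ell(F)-\ell(F^*)$ be its excess length. Let $\ch(F)$ be the number of units whose neighbors in $F$ differ from their neighbors in $F^*$.

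\begin{theorem}[Stability]\label{t:stab}
Suppose Assumption~\ref{a:design} holds and $d\ge2$. For every $\beta>0$, there are a constant $C_\beta$ and random variables $G_n\ge0$ with $\limsup_n\E[G_n]/n\le\beta$ such that, almost surely,
\[
\ch(F)\le G_n+C_\beta\,\exc(F)\qquad\text{for every cover }F.
\]
\end{theorem}

The optimal length is $O_\Prob(n)$. Hence a cover whose length is within a factor $1+o_\Prob(1)$ of the minimum changes the matches of only $o_\Prob(n)$ units. In particular, we can approximate $F^*$ by solving separate problems on blocks of bounded average size.

\subsection{The limit law of stratum sizes}

\begin{theorem}[Law of large numbers]\label{t:lln}
For every $d\ge1$ and $p\in(0,1)$, there is a positive integer-valued random variable $\mathsf D_p$, with finite moments and a law depending only on $(d,p)$, for which the following holds. Under Assumption~\ref{a:design}, if $h$ is continuous and $\phi$ has at most polynomial growth, then
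\[
\frac1n\sum_iZ_i\,h(S_i)\,\phi(D_i)\ \xrightarrow{\Prob}\ \int_{\mathcal S}e(s)\,h(s)\,\E[\phi(\mathsf D_{e(s)})]\,f(s)\,ds .
\]
The same statement holds with $1-Z_i$ and $1-e$ in place of $Z_i$ and $e$.
\end{theorem}

The law of $\mathsf D_p$ does not involve $f$. It can therefore be tabulated once, by matching uniform points with constant treatment probability $p$. Two of its summaries govern inference:
\begin{align*}
v_d(p)&=2-p+p\,\E[\mathsf D_p(\mathsf D_p-1)]+(1-p)\,\E[1/\mathsf D_{1-p}],\\
b_d(p)&=p\,\E[\mathsf D_p^2]+(1-p)\,\E[\mathsf D_{1-p}^2].
\end{align*}

\subsection{Asymptotic distribution of the estimator}

\begin{theorem}[Asymptotic normality]\label{t:clt}
Suppose Assumptions~\ref{a:design}--\ref{a:out} hold. For every $d\ge1$,
$\sqrt n(\widehat\tau-\tau-B_n)\xrightarrow{d}N(0,V)$, where
\begin{equation}\label{eq:V}
V=\mathrm{Var}\{\delta(S)\}+\E\big[\sigma_1^2(S)\,v_d\{e(S)\}+\sigma_0^2(S)\,v_d\{1-e(S)\}\big].
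\end{equation}
Moreover, $B_n=O_\Prob(n^{-1})$ if $d=1$, and $B_n=o_\Prob(n^{-1/d})$ if $d\ge2$. Consequently, $\sqrt n(\widehat\tau-\tau)\xrightarrow{d}N(0,V)$ for $d\le2$.
\end{theorem}

A bound on matching distances alone gives $B_n=O_\Prob(n^{-1/d})$, which is not enough when $d=2$. The improvement holds because, in the limit, a unit is equally likely to be matched in a direction and in its opposite.

\begin{remark}[Bias correction]
Let $\widehat B_n$ be $B_n$ with $\mu_z$ replaced by a differentiable estimate $\widehat\mu_z$, as in Abadie and Imbens (2011). Suppose $\sup_s\|\nabla\widehat\mu_z(s)-\nabla\mu_z(s)\|=o_\Prob(n^{1/d-1/2})$. The mean value theorem and $\ell(F^*)=O_\Prob(n)$ give $\widehat B_n-B_n=o_\Prob(n^{-1/2})$. Thus $\sqrt n(\widehat\tau-\widehat B_n-\tau)$ has the same normal limit in any dimension.
\end{remark}

\subsection{Inference on the average treatment effect}

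In practice, $\widehat\tau$ is often computed by regressing $Y$ on $Z$ with weights $W_i$ and clustering on strata. The resulting squared standard error is $\widehat V_{\mathrm{cl}}/n$, where
$\widehat V_{\mathrm{cl}}=n^{-1}\sum_m n_m^2(\widehat\tau_m-\widehat\tau)^2$.

\begin{corollary}[Clustered variance]\label{c:var}
Under Assumptions~\ref{a:design}--\ref{a:out},
\[
\widehat V_{\mathrm{cl}}\ \xrightarrow{\Prob}\ V+\E\big[b_d\{e(S)\}\{\delta(S)-\tau\}^2\big].
\]
If $\widehat\delta$ is uniformly consistent for $\delta$, then
$\widehat V_{\mathrm{cl}}-n^{-1}\sum_iD_i^2\{\widehat\delta(S_i)-\widehat\tau\}^2\xrightarrow{\Prob}V$.
\end{corollary}

For $d\le2$, the clustered Wald interval therefore has at least nominal limiting coverage. Its coverage is exact if and only if $\delta$ is constant. The corrected variance gives exact limiting coverage in either case.

\section{Relation to nearest-neighbor matching and the efficiency bound}

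Two familiar variances have the form \eqref{eq:V}. The efficiency bound $V_{\mathrm{eff}}$ for the data $(S,Z,Y)$ uses $1/p$ in place of $v_d(p)$ (Hahn, 1998). The variance $V_{\mathrm{nn}}$ of single nearest-neighbor matching with replacement uses
\[
v_d^{\mathrm{nn}}(p)=3-2p+\alpha_d(1-p)^2/p
\]
(Abadie and Imbens, 2006; Chen and Han, 2024). Here $\alpha_d$ is the second moment of the volume of the typical Voronoi cell of a unit-rate Poisson process. In particular, $\alpha_1=3/2$ and $\alpha_2\approx1.28$.

\begin{theorem}[Variance comparison]\label{t:comp}
For every $d\ge1$ and $p\in(0,1)$, we have $1/p<v_d(p)<v_d^{\mathrm{nn}}(p)$. Hence $V_{\mathrm{eff}}<V<V_{\mathrm{nn}}$ under Assumptions~\ref{a:design}--\ref{a:out}. In addition, $p\,v_d(p)\to\alpha_d$ as $p\to0$.
\end{theorem}

Thus global optimization always improves on a single nearest neighbor, but it never attains efficiency. For a rare treatment and a scalar score, the treated-arm component of the variance is about $50\%$ above its efficient value.

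\section{Discussion}

Optimal full matching is defined globally, yet almost all of its strata can be recovered from local problems. This is why its limiting variance depends on the design only through the universal function $v_d$.

Our results have three limitations. First, the matching variable is a fixed function of the covariates. Estimating a score on the same sample can change the variance (Abadie and Imbens, 2016), and we do not treat that case. Second, we do not consider calipers or restrictions on stratum size. Third, we characterize and bound $v_d$, but give neither a closed form nor a rate of convergence.

\appendix
\section*{Supplementary material}
\setcounter{section}{1}
\setcounter{subsection}{0}

Throughout, $c$ and $C$ are positive constants that do not depend on $n$, and $B(x,R)$ is a closed ball. On $\Omega_n=n^{1/d}\mathcal S$, the joint density of position and arm for one unit lies between $c/n$ and $C/n$. Let $\rho_i$ be the rescaled distance from $i$ to its nearest unit in the other arm. Let $K_i$ be the number of units whose nearest unit in the other arm is $i$.

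\subsection{Basic estimates}

\begin{lemma}\label{l:basic}
(i) Every edge of a cover $F$ satisfies $\ell_{ij}\le\rho_i+\rho_j+\exc(F)$. Almost surely, $D_i\ge2$ implies $D_i\le K_i$.

(ii) All moments of $\rho_i$, $K_i$ and $D_i$ are bounded in $n$, and $\E\sum_{ij\in F^*}\ell_{ij}^2=O(n)$. On the original scale, the largest stratum diameter is $o_\Prob(1)$.
\end{lemma}

\begin{proof}
(i) Replacing $ij$ by the shortest edges at $i$ and at $j$ gives a cover, which proves the first claim. If $D_i\ge2$ and $j\sim i$, then replacing $ij$ by the shortest edge at $j$ also gives a cover. So $\ell_{ij}=\rho_j$.

(ii) By convexity, $\mathrm{vol}\{B(x,t)\cap\Omega_n\}\ge ct^d$ for $x\in\Omega_n$ and $t\le\mathrm{diam}(\Omega_n)$. Conditionally on any fixed number of units that include $i$, it follows that
\begin{equation}\label{eq:tail}
\Prob(\rho_i\ge t)\le e^{-ct^d}
\end{equation}
for large $n$. This bounds the moments of $\rho_i$ and gives $\max_i\rho_i=O_\Prob\{(\log n)^{1/d}\}$. If $k$ specified units are all counted by $K_i$, apply \eqref{eq:tail} to the one farthest from $i$. The $k$th factorial moment of $K_i$ is then at most $C^k\int\exp(-c\max_l\|y_l\|^d)\,dy_1\cdots dy_k<\infty$. The other claims follow from (i), which gives $D_i\le1+K_i$ and $\sum_{ij\in F^*}\ell_{ij}^2\le2\sum_iD_i\rho_i^2$.
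\end{proof}

Give each unit an independent uniform label. Let $\mathcal P_{\lambda,p}$ be a Poisson process of rate $\lambda$ with a point added at the origin, carrying independent Bernoulli$(p)$ arms and uniform labels. A \emph{local rule} assigns a bounded value $\chi_i$ to each unit, as a measurable function of the marked configuration translated by $-x_i$. We require that, for almost every realization of each $\mathcal P_{\lambda,p}$, the value at the origin is unaffected by changes outside some bounded ball. Write $\bar\chi(\lambda,p)$ for the mean of that value. The next lemma is the standard stabilization argument of Penrose and Yukich (2003).

\begin{lemma}\label{l:local}
For a local rule and continuous $h$, $n^{-1}\sum_ih(S_i)\chi_i\to\E[h(S)\bar\chi\{f(S),e(S)\}]$ in $L^2$.
\end{lemma}

\begin{proof}
Condition on $S_1=s_1$ and $S_2=s_2$, two distinct interior points. For fixed $R$, the translated configurations in $B(x_1,R)$ and $B(x_2,R)$ converge jointly in total variation to the restrictions of independent processes $\mathcal P_{f(s_k),e(s_k)}$, $k=1,2$. Letting $R\to\infty$ shows that the conditional means of $\chi_1$ and $\chi_1\chi_2$ converge to the corresponding Poisson mean and product of means. Bounded convergence gives the first two moments of the average.
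\end{proof}

\subsection{Dual radii}

Call a vector $u\ge0$ \emph{feasible} if $u_i+u_j\le\ell_{ij}$ for every treated $i$ and control $j$. Geometrically, the balls $B(x_i,u_i)$ from different arms do not overlap. For a complete bipartite graph with any nonnegative edge costs, the minimum cost of a cover equals the maximum of $\sum_iu_i$ over feasible $u$ (Schrijver, 2003, Chapter 19). For every cover $F$,
\begin{equation}\label{eq:gap}
\ell(F)-\sum_iu_i=\sum_{ij\in F}(\ell_{ij}-u_i-u_j)+\sum_iu_i\{\deg_F(i)-1\}.
\end{equation}
The set $\mathcal U$ of maximizers therefore consists of the feasible $u$ with $u_i+u_j=\ell_{ij}$ on $F^*$ and $u_i=0$ whenever $D_i\ge2$.

Use signed coordinates $y_i=(2Z_i-1)u_i$. Then $\mathcal U$ is defined by bounds on single coordinates and on differences $y_i-y_j$. It is thus closed under coordinatewise maxima and minima, as in Shapley and Shubik (1971). Being compact, it has a largest element $y^+$ and a smallest element $y^-$, with radii $u^+$ and $u^-$. Define the midpoint, widths and slacks by
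\[
\bar u=(u^++u^-)/2,\qquad w_i=y_i^+-y_i^-,\qquad r_{ij}=\ell_{ij}-\bar u_i-\bar u_j .
\]
The slacks of an edge $ij$ under $u^+$ and $u^-$ are nonnegative, have average $r_{ij}$, and differ by $|w_i-w_j|$. Hence
\begin{equation}\label{eq:width}
|w_i-w_j|\le2r_{ij},\qquad \bar u_i\ge w_i/2,\qquad |u_i-\bar u_i|\le w_i/2\quad(u\in\mathcal U).
\end{equation}
If $w_i>0$, then $D_i=1$ and the neighbor of $i$ has the same width. So $i$ belongs to a stratum of size two.

\subsection{Proof of Theorem~\ref{t:stab}}

Let $d\ge2$. We show that a unit can change its match cheaply only if it is nearly tied, or if its radius constrains many other radii. Lemmas~\ref{l:tie} and~\ref{l:piv} show that both events are rare.

We first record two facts. For distinct points $a_1,\dots,a_k$ with $k\ge1$, any function $g(x)=\sum_l\pm\|x-a_l\|$ is real analytic on the connected set $\mathbb R^d\setminus\{a_1,\dots,a_k\}$. It is not constant, because it is not differentiable at $a_1$. Its level sets are therefore null. It follows that $F^*$ is almost surely unique, and that for any cube $Q$,
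\begin{equation}\label{eq:level}
\sup_{a\in\mathbb R}\mathrm{vol}\{x\in Q:|g(x)-a|\le\eta\}\to0\qquad(\eta\to0).
\end{equation}

Next, let $\mathcal N_i=\{k\ne i:\ell_{ik}\le\rho_i+\rho_k+1\}$, which includes units of both arms. For $R\ge1$ and $\theta\in(0,1)$, call $i$ \emph{regular} if the following hold:
\begin{itemize}
\item[(a)] $B(x_i,R+1)\subset\Omega_n$;
\item[(b)] all units of $\mathcal N_i$ lie in $B(x_i,R)$;
\item[(c)] for distinct units $j,k\ne i$ in $B(x_i,R)$, the point $x_k$ is at distance at least $\theta$ from the line through $x_i$ and $x_j$.
\end{itemize}
Condition (a) fails with probability $o(1)$. If (b) fails, then either $\rho_i>(R-1)/2$, or some $k$ has $\ell_{ik}>R$ and $\rho_k\ge(\ell_{ik}-1)/2$. By \eqref{eq:tail} and a union bound, the probability of this tends to zero as $R\to\infty$, uniformly in large $n$. Condition (c) fails with probability at most $CR^{d+1}\theta^{d-1}$. Choosing $R$ and then $\theta$, we can make the upper limit of the probability of irregularity as small as we wish.

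Call $i$ \emph{$\eta$-tied} if some cover with excess at most $\eta$ gives $i$ different neighbors from those in $F^*$.

\begin{lemma}\label{l:tie}
$\lim_{\eta\to0}\limsup_n\Prob(\text{unit $1$ is $\eta$-tied})=0$.
\end{lemma}

\begin{proof}
Take $\eta\le1$, and condition on $Z_1$ and all other units. The shortest cover in which unit $1$ has neighbor set $A$ has length $\sum_{j\in A}\|x_1-x_j\|+c_A$, where $c_A$ does not depend on $x_1$. Suppose unit $1$ is regular and $\eta$-tied. Then two such expressions, for distinct sets $A$ and $A'$, differ by at most $\eta$. By Lemma~\ref{l:basic}(i), both sets lie in $\mathcal N_1$, and hence in $B(x_1,R)$.

Cover $\Omega_n$ by $O(n)$ unit grid cubes $Q$. Let $\omega_Q$ be the positions of the other units within distance $R$ of $Q$, translated so that $Q$ becomes $[0,1]^d$. For a finite configuration $\omega$, sum the left side of \eqref{eq:level} on $[0,1]^d$ over the functions $g$ given by distinct subsets $A,A'$ of $\omega$. Let $\psi_\eta(\omega)$ be the minimum of this sum and $1$. Then
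\[
\Prob(\text{unit 1 is regular and $\eta$-tied})\le\frac Cn\sum_Q\E[\psi_\eta(\omega_Q)]
\le C\sum_{k\ge0}\frac{C^k}{k!}\int_{H^k}\psi_\eta ,
\]
where $H$ is the $R$-neighborhood of $[0,1]^d$. The last expression does not depend on $n$. It tends to zero by \eqref{eq:level} and dominated convergence.
\end{proof}

Fix $\gamma>0$. Call a stratum \emph{short} if it consists of two units at distance at most $2\gamma$. Deleting a short stratum $A$ leaves an optimal cover of the remaining units. Let $y^A$ be the largest signed dual solution for those units. Say that $A$ \emph{affects} a treated unit $k\notin A$ if $y_k^A>y_k^++2\gamma$.

\begin{lemma}\label{l:short}
Each treated unit is affected by at most one short stratum.
\end{lemma}

\begin{proof}
Let $A$ and $B$ be distinct short strata. Restrictions of $y^+$ remain dual optimal after deletion, so $y^A\ge y^+$ and $y^B\ge y^+$ wherever they are defined. Put $y=y^+$ on $A\cup B$, and elsewhere put
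\[
y=\max\{y^+,\ \min(y^A,y^B)-2\gamma\}.
\]
We check that $y$ is dual optimal for the whole configuration.

Outside $A\cup B$, constraints on differences are preserved by maxima, minima and shifts. Constraints on single coordinates hold because $y^+\le y\le y^A$. The edges of $A$ and $B$ remain tight. If a treated unit $i$ lies in $A\cup B$, then $y_i-y_j\le y_i^+-y_j^+\le\ell_{ij}$ for every control $j$.

It remains to consider a treated unit $i\notin A\cup B$ and a control $j\in A\cup B$, say $j\in A$. Since $y_i^B\le\ell_{ij}$ and $y_j^+\ge-2\gamma$, we have $y_i^B-2\gamma\le\ell_{ij}+y_j^+$. The same upper bound holds for $y_i^+$, so $y_i-y_j\le\ell_{ij}$.

Maximality now gives $y\le y^+$. Thus $\min(y^A,y^B)\le y^++2\gamma$ outside $A\cup B$.
\end{proof}

For $\eta\in(0,1/2]$ and an integer $L\ge1$, call a treated unit $i$ \emph{pivotal} if $w_i\ge\eta$ and at least $L$ treated units $k$ satisfy
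\begin{equation}\label{eq:piv}
u_k^+-u_k\ge u_i^+-u_i-\eta/8\qquad\text{for all }u\in\mathcal U .
\end{equation}

\begin{lemma}\label{l:piv}
For fixed $\eta$, $\lim_{L\to\infty}\limsup_n\Prob(\text{unit $1$ is pivotal})=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: there is free space near a pivotal unit.}
Let $i$ be regular and pivotal, and let $j\sim i$. Then $\bar u_i,\bar u_j\ge\eta/2$ and $\bar u_i+\bar u_j=\ell_{ij}\le R$. Let $x^\circ$ be the point where the two balls touch. For a treated unit $k\in\mathcal N_i$, feasibility gives
\[
\|x_k-x^\circ\|-\bar u_k\ \ge\ \|x_k-x^\circ\|+\|x^\circ-x_j\|-\|x_k-x_j\|.
\]
For a control $k\in\mathcal N_i\setminus\{j\}$, the same holds with $x_i$ in place of $x_j$. By (b), (c) and compactness, the right side is at least some $\zeta=\zeta(R,\theta,\eta)\in(0,\eta/8]$. For $k\notin\mathcal N_i\cup\{i\}$, the left side is at least $\ell_{ik}-\rho_i-\rho_k>1$, because $\bar u\le\rho$.

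Move $x^\circ$ by $\zeta/2$ in a direction perpendicular to $x_i-x_j$, and call the new point $z_i$. Define $4\gamma=(R^2+\zeta^2/4)^{1/2}-R$, so that $4\gamma\le\zeta/2$ and $\gamma\le\eta/64$. Using Pythagoras' theorem for $k=i,j$, we obtain
\begin{equation}\label{eq:free}
\|z_i-x_k\|\ge\bar u_k+4\gamma\quad\text{for all }k,\qquad \|z_i-x_i\|\le\bar u_i+\eta/16 .
\end{equation}
Also $B(z_i,\gamma)\subset B(x_i,R+1)\subset\Omega_n$.

\emph{Step 2: a pair inserted there affects $L$ units.}
Add a treated unit $a$ and a control $b$ anywhere in $B(z_i,\gamma)$. Extend $\bar u$ by giving each of them radius $\ell_{ab}/2$. This vector is feasible by \eqref{eq:free}, so $F^*\cup\{ab\}$ is optimal by \eqref{eq:gap}.

Let $u'$ be the radii of the largest signed dual solution of the enlarged configuration. Its restriction to the original units belongs to $\mathcal U$, and
\[
u_i'\le\ell_{ib}\le\bar u_i+\eta/16+\eta/64\le u_i^+-3\eta/8 .
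\]
By \eqref{eq:piv}, at least $L$ treated units have $u_k^+-u_k'\ge\eta/4>2\gamma$. The short stratum $\{a,b\}$ affects all of them.

\emph{Step 3: counting.}
Draw $n+2$ units, still rescaled by $n^{1/d}$. Let $E$ be the event that the last two form a short stratum that affects at least $L$ units. By Lemma~\ref{l:short}, there are at most $(n+2)/L$ such strata. Exchangeability gives $\Prob(E)\le2/\{(n+1)L\}$.

Let $N$ be the number of regular pivotal units in the configuration of the first $n$ units. Conditionally on that configuration, each of them offers an insertion as in Step 2 with probability at least $(c\gamma^d/n)^2$. Regular treated units are $\theta$-separated, by (c) with $j$ the nearest control. Hence at most $N_0=N_0(R,\theta)$ of these insertion events can occur together. It follows that
\[
\Prob(E)\ge\frac{\E[N]}{N_0}\Big(\frac{c\gamma^d}{n}\Big)^2 ,
\]
so $\E[N]\le C(R,\theta,\eta)\,n/L$. Since the expected fraction of irregular units can be made arbitrarily small, the lemma follows.
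\end{proof}

\begin{proof}[Completion of the proof]
Fix $\eta\le1/2$ and $L$, put $\kappa=\eta/(16L)$, and let $F$ be any cover. Call an edge $ij\in F$ \emph{bad} if $r_{ij}>\kappa$, or if it has an endpoint with width at least $\eta/2$ and $F$-degree at least two. By \eqref{eq:gap} with $u=\bar u$, and by \eqref{eq:width}, the number of bad edges is at most $(1/\kappa+8/\eta)\exc(F)$.

Consider a treated unit $i$ that is not $2\eta$-tied and has an edge $ij\in F\setminus F^*$ that is not bad. Every cover containing $ij$ has excess greater than $2\eta$. Applied to $F^*\cup\{ij\}$, this shows that $\ell_{ij}>2\eta$. It also shows that $F^*$ stays optimal if the cost of $ij$ is lowered by $2\eta$. A dual solution $u$ for the modified costs belongs to $\mathcal U$. Therefore \eqref{eq:width} gives
\[
2\eta\le\ell_{ij}-u_i-u_j\le r_{ij}+(w_i+w_j)/2\le2\kappa+w_i ,
\]
and so $w_i\ge\eta$.

Start a walk at $i_0=i$. For $t=0,\dots,L-1$, let $j_t$ be the neighbor of $i_t$ in $F^*$, and choose an edge $j_ti_{t+1}\in F$. Stop if this edge is bad. By \eqref{eq:width}, each completed step lowers the width by at most $2\kappa$, so all widths reached are at least $\eta/2$. Thus each $\{i_t,j_t\}$ is a stratum, and both endpoints of each traversed edge of $F$ have $F$-degree one. The walk can therefore be retraced uniquely. In particular, a given bad edge stops at most $L$ such walks.

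Suppose the walk completes $L$ steps. If a treated unit repeats, retracing shows that the walk returns to $i$, necessarily through the edge $ij$. Exchange the $F^*$-edges of this cycle for its $F$-edges. The result is a cover containing $ij$ with excess at most $L\kappa$, a contradiction. Hence $i_0,\dots,i_L$ are distinct. For $u\in\mathcal U$,
\[
u_{i_{t+1}}-u_{i_t}\le\ell_{i_{t+1}j_t}-\ell_{i_tj_t}\le u^+_{i_{t+1}}-u^+_{i_t}+2\kappa .
\]
Summing over $t$ proves \eqref{eq:piv} for $k=i_1,\dots,i_L$. So $i$ is pivotal.

The number of treated units touching $F\setminus F^*$ is thus at most the number of $2\eta$-tied or pivotal units, plus $L+1$ times the number of bad edges. Exchanging the arms gives the corresponding bound for controls. Every edge of $F^*\setminus F$ has an endpoint of $F^*$-degree one, and that endpoint touches $F\setminus F^*$. Hence $\ch(F)$ is at most twice the sum of the two bounds. Choose $\eta$ by Lemma~\ref{l:tie} and then $L$ by Lemma~\ref{l:piv}.
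\end{proof}

\subsection{Proof of Theorem~\ref{t:lln}}

We first find functions $\pi(p,k)$ such that, for every $k\ge1$,
\begin{equation}\label{eq:pi}
\frac1n\sum_ih(S_i)\,\I(Z_i=1,D_i=k)\xrightarrow{\Prob}\E[h(S)\,\pi\{e(S),k\}].
\end{equation}

\emph{Dimension $d\ge2$.}
Fix $q\in(0,1)$. Call a unit a seed if its label is at most $q$, and group units into blocks by their nearest seed. Use a single block if there is no seed. Give an edge the gain $g_{ij}=\rho_i+\rho_j-\ell_{ij}$, which is at most $\min(\rho_i,\rho_j)$. In each block, choose disjoint edges of maximum total gain, breaking ties by the labels. Then add the shortest edge at every unit that is still uncovered, and call the resulting cover $F_q$. Its length is at most $\sum_i\rho_i$ minus the total gain chosen.

Let $M$ contain one edge from each stratum of $F^*$. Then $\ell(F^*)\ge\sum_i\rho_i-\sum_{ij\in M}g_{ij}$. The edges of $M$ that lie within blocks are admissible choices in the construction of $F_q$. Each of its other edges has $\ell_{ij}\le2\max(\rho_i,\rho_j)$. Therefore
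\[
\exc(F_q)\le\sum_i\rho_iI_i ,
\]
where $I_i$ indicates that some unit within distance $2\rho_i$ of $i$ belongs to another block.

Poisson--Voronoi cells are bounded and are determined by the points in a bounded region. A unit whose shortest edge ends at $i$ lies in the Voronoi cell of $i$ among the units of the arm of $i$. So the neighbors of $i$ in $F_q$ depend on finitely many cells and nearest-neighbor distances. It follows that $I_i$, and bounded functions of the edges of $F_q$ at $i$, are local rules.

The Poisson mean of $I_i$ tends to zero as $q\to0$. Indeed, by scaling, a fixed ball meets a cell boundary of the seeds with probability tending to zero. Lemmas~\ref{l:basic} and~\ref{l:local} and the Cauchy--Schwarz inequality give $\lim_{q\to0}\limsup_n\E[\exc(F_q)]/n=0$. Theorem~\ref{t:stab} now yields
\begin{equation}\label{eq:approx}
\lim_{q\to0}\limsup_n\E[\ch(F_q)]/n=0 .
\end{equation}

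Let $\pi_q(p,k)$ be the Poisson mean of $\I\{Z_i=1,\deg_{F_q}(i)=k\}$. It does not depend on $\lambda$, because the construction is scale invariant. Apply Lemma~\ref{l:local} and \eqref{eq:approx} with uniform $S$, $e\equiv p$ and $h\equiv1$. For small $q$, all the numbers $\pi_q(p,k)$ approximate the same sample fraction, so they are Cauchy as $q\to0$. Call the limit $\pi(p,k)$. For a general design, Lemma~\ref{l:local}, \eqref{eq:approx} and bounded convergence prove \eqref{eq:pi}.

\emph{Dimension $d=1$.}
Optimal covers need not be unique, but their degrees are. The gaps between consecutive points are almost surely linearly independent over the rationals. So all optimal covers cross each gap the same number of times. Suppose edges $ij$ and $i'j'$ of optimal covers cross a gap with their treated endpoints $i,i'$ on opposite sides. Then, for $u\in\mathcal U$,
\[
\ell_{ij'}+\ell_{i'j}<\ell_{ij}+\ell_{i'j'}=u_i+u_j+u_{i'}+u_{j'},
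\]
contrary to feasibility. The signed crossing numbers are therefore unique. The degree of a unit is the absolute difference of these numbers on its two sides.

Take four consecutive units such that the first two belong to different arms and so do the last two. Call the middle gap a barrier if it exceeds the sum of the two outer gaps. Any edge across a barrier has $\ell_{ij}>\rho_i+\rho_j$, so it belongs to no optimal cover. The problem thus separates at barriers. A Poisson process almost surely has barriers on both sides of the origin. Hence $\I(Z_i=1,D_i=k)$ is itself a scale-invariant local rule, and Lemma~\ref{l:local} proves \eqref{eq:pi}.

\emph{Conclusion.}
For the uniform design with $e\equiv p$, the moment bounds in Lemma~\ref{l:basic} show that $\sum_k\pi(p,k)=p$ and that $\Prob(\mathsf D_p=k)=\pi(p,k)/p$ defines a law with finite moments. For a general design, the same bounds extend \eqref{eq:pi} by truncation to functions of polynomial growth. Exchanging the arms proves the statement for controls. \qed

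\subsection{Proofs of Theorem~\ref{t:clt} and Corollary~\ref{c:var}}

Every stratum $A$ satisfies
\begin{align}
\sum_{i\in A}Z_iW_i^2&=\sum_{i\in A}\big[Z_i\{1+D_i(D_i-1)\}+(1-Z_i)(2+1/D_i)\big],\label{eq:id1}\\
|A|^2&=\sum_{i\in A}(1+D_i^2).\label{eq:id2}
\end{align}
Both sides of \eqref{eq:id1} equal $(k+1)^2$ for one treated unit and $k$ controls, and $(k+1)^2/k$ for $k$ treated units and one control. Both sides of \eqref{eq:id2} equal $(k+1)^2$ in either case.

Stratum diameters vanish uniformly and $\sigma_z^2$ is uniformly continuous. So \eqref{eq:id1}, its counterpart for controls, and Theorem~\ref{t:lln} give
\begin{equation}\label{eq:noise}
\frac1n\sum_iW_i^2\sigma^2_{Z_i}(S_i)\xrightarrow{\Prob}V-\mathrm{Var}\{\delta(S)\}.
\end{equation}
Condition on the design, that is, on all $(S_i,Z_i)$ and on $F^*$. The $\epsilon_i$ are then independent and centered, with bounded fourth moments. Since $W_i\le1+D_i$, we have $n^{-2}\sum_iW_i^4=O_\Prob(n^{-1})$. Lyapunov's theorem shows that the conditional characteristic function of $n^{-1/2}\sum_i(2Z_i-1)W_i\epsilon_i$ converges in probability to that of a centered normal with variance \eqref{eq:noise}. The first term of \eqref{eq:dec} is a function of the design and obeys the ordinary central limit theorem. Multiplying characteristic functions proves $\sqrt n(\widehat\tau-\tau-B_n)\xrightarrow{d}N(0,V)$.

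For the bias, $|B_n|\le Cn^{-1-1/d}\ell(F^*)$ and $\ell(F^*)\le\sum_i\rho_i=O_\Prob(n)$. This settles $d=1$. For $d\ge2$, define the mean displacement
\[
\xi_i(F)=\frac1{\deg_F(i)}\sum_{j:\,ij\in F}(x_i-x_j).
\]
Uniform continuity of the gradients gives
\[
n^{1/d}B_n=\frac1n\sum_i(2Z_i-1)\nabla\mu_{1-Z_i}(S_i)^\top\xi_i(F^*)+o_\Prob(1).
\]
Each coordinate of $\I\{Z_i=z,\ \|\xi_i(F_q)\|\le T\}\,\xi_i(F_q)$ is a local rule. Its Poisson mean is zero, because reflection through the origin preserves the law of the process and reverses the sign of the rule. By Lemma~\ref{l:local} and \eqref{eq:approx}, the average in the last display, restricted to $\|\xi_i(F^*)\|\le T$, tends to zero. The rest has expected absolute value at most $C/T$, since $\E\sum_i\|\xi_i(F^*)\|^2=O(n)$ by Lemma~\ref{l:basic}. Letting $T\to\infty$ proves Theorem~\ref{t:clt}.

For the corollary, let $\delta_m$ be the value of $\delta$ at the first unit of stratum $m$. Let $\bar\epsilon_m$ be the treated-minus-control difference of its mean errors. Since $\widehat\tau$ is consistent,
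\[
\widehat\tau_m-\widehat\tau=\delta_m-\tau+\bar\epsilon_m+o_\Prob(1)
\]
uniformly in $m$. Given the design, $n^{-1}\sum_mn_m^2(\delta_m-\tau+\bar\epsilon_m)^2$ has variance at most $Cn^{-2}\sum_mn_m^4=O_\Prob(n^{-1})$. Its conditional mean is the left side of \eqref{eq:noise} plus $n^{-1}\sum_mn_m^2(\delta_m-\tau)^2$. By \eqref{eq:id2} and Theorem~\ref{t:lln}, the latter converges to $\E[(1+b_d\{e(S)\})\{\delta(S)-\tau\}^2]$. The uniform remainder is negligible because $n^{-1}\sum_mn_m^2=O_\Prob(1)$. This gives the limit of $\widehat V_{\mathrm{cl}}$. Finally, Theorem~\ref{t:lln} and uniform consistency of $\widehat\delta$ show that the subtracted term converges to $\E[b_d\{e(S)\}\{\delta(S)-\tau\}^2]$. \qed

\subsection{Proof of Theorem~\ref{t:comp}}

Take $S$ uniform on a unit cube and $e\equiv p$.

\emph{Strata of size three have positive density.}
Consider the following event around a treated unit, translated to the origin. The ball $B(0,1)$ contains exactly two other units, both controls in $B(0,0.1)$. Moreover, every point of norm $1.1$ is within $0.1$ of a unit from each arm. This event has positive Poisson probability and depends only on $B(0,1.2)$.

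On this event, the three inner units have $\rho\le0.1$. An outer unit of norm $t>1$ has $\rho\le|t-1.1|+0.1$. Its distance from an inner unit is at least $t-0.1$, which exceeds the sum of these two bounds. By Lemma~\ref{l:basic}(i), the inner units form a stratum. Lemma~\ref{l:local} gives $\Prob(\mathsf D_p=2)>0$ for every $p$.

\emph{Lower bound.}
Since $\sum_iZ_iW_i=n$, identity \eqref{eq:id1} gives
\[
\frac1n\sum_iZ_i(W_i-1/p)^2\xrightarrow{\Prob}v_d(p)-1/p .
\]
A treated unit of degree two has weight $3$, and the neighbors of a control of degree two have weight $3/2$. Both weights occur with positive density, so the limit is positive.

\emph{Upper bound.}
Let $\mathsf K$ be the value of $K_i$ at a treated origin in the Poisson process. Let $\mathcal V$ be the volume of the typical unit-rate Voronoi cell. Then $\mathsf K$ is mixed Poisson with mean $(1-p)\mathcal V/p$, so $\E[\mathsf K(\mathsf K-1)]=\alpha_d(1-p)^2/p^2$. By Lemmas~\ref{l:basic} and~\ref{l:local}, the empirical moments of $K_i$ among treated units converge to those of $\mathsf K$. Since $D_i(D_i-1)\le K_i(K_i-1)$, we obtain
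\[
p\,\E[\mathsf D_p(\mathsf D_p-1)]\le\alpha_d(1-p)^2/p .
\]
Together with $\E[1/\mathsf D_{1-p}]<1$, this proves $v_d(p)<v_d^{\mathrm{nn}}(p)$.

\emph{Small $p$.}
By the proof of Lemma~\ref{l:basic}(i), each stratum has at most one control that is not joined to its nearest treated unit. Hence $\sum_iZ_i(K_i-D_i)_+\le\sum_iZ_i$. Also $K_i^2-D_i^2\le2K_i^{3/2}(K_i-D_i)_+^{1/2}$. The Cauchy--Schwarz inequality and passage to the limit give
\[
\E[\mathsf D_p^2]\ge\E[\mathsf K^2]-2\{\E[\mathsf K^3]\}^{1/2}=\alpha_dp^{-2}-O(p^{-3/2}).
\]
Because $\E[\mathsf D_p]\le1+\E[\mathsf K]=1/p$, it follows that $\liminf_{p\to0}p\,v_d(p)\ge\alpha_d$. The upper bound gives the reverse inequality. \qed

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Abadie, A. and Imbens, G. W. (2006). Large sample properties of matching estimators for average treatment effects. \emph{Econometrica} 74, 235--267.

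Abadie, A. and Imbens, G. W. (2011). Bias-corrected matching estimators for average treatment effects. \emph{Journal of Business \& Economic Statistics} 29, 1--11.

Abadie, A. and Imbens, G. W. (2016). Matching on the estimated propensity score. \emph{Econometrica} 84, 781--807.

Abadie, A. and Spiess, J. (2022). Robust post-matching inference. \emph{Journal of the American Statistical Association} 117, 983--995.

Aldous, D. J. (2001). The $\zeta(2)$ limit in the random assignment problem. \emph{Random Structures \& Algorithms} 18, 381--418.

Austin, P. C. and Stuart, E. A. (2017). Estimating the effect of treatment on binary outcomes using full matching on the propensity score. \emph{Statistical Methods in Medical Research} 26, 2505--2525.

Bai, Y., Huang, X., Romano, J. P., Shaikh, A. M. and Tabord-Meehan, M. (2026). Graph-Laplacian variance estimators for finely stratified experiments. arXiv:2608.10177.

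Burton, R. M. and Keane, M. (1989). Density and uniqueness in percolation. \emph{Communications in Mathematical Physics} 121, 501--505.

Chen, S. and Han, F. (2024). On the limiting variance of matching estimators. arXiv preprint.

Fogarty, C. B. (2018). On mitigating the analytical limitations of finely stratified experiments. \emph{Journal of the Royal Statistical Society B} 80, 1035--1056.

Hahn, J. (1998). On the role of the propensity score in efficient semiparametric estimation of average treatment effects. \emph{Econometrica} 66, 315--331.

Hansen, B. B. (2004). Full matching in an observational study of coaching for the SAT. \emph{Journal of the American Statistical Association} 99, 609--618.

Hansen, B. B. (2008). The prognostic analogue of the propensity score. \emph{Biometrika} 95, 481--488.

Hansen, B. B. (2009). Propensity score matching to recover latent experiments: diagnostics and asymptotics. Technical report, University of Michigan.

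Hansen, B. B. and Klopfer, S. O. (2006). Optimal full matching and related designs via network flows. \emph{Journal of Computational and Graphical Statistics} 15, 609--627.

Khandwawala, M. and Sundaresan, R. (2014). Belief propagation for optimal edge cover in the random complete graph. \emph{Annals of Applied Probability} 24, 2414--2454.

Krishnan, K. and Ray, G. (2024). Uniqueness and CLTs for the ground state of the disordered monomer-dimer model on $\mathbb Z^d$. arXiv preprint.

Leacy, F. P. and Stuart, E. A. (2014). On the joint use of propensity and prognostic scores in estimation of the average treatment effect on the treated: a simulation study. \emph{Statistics in Medicine} 33, 3488--3508.

Lin, Z., Ding, P. and Han, F. (2023). Estimation based on nearest neighbor matching: from density ratio to average treatment effect. \emph{Econometrica} 91, 2187--2217.

Penrose, M. D. and Yukich, J. E. (2003). Weak laws of large numbers in geometric probability. \emph{Annals of Applied Probability} 13, 277--303.

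Rosenbaum, P. R. (1991). A characterization of optimal designs for observational studies. \emph{Journal of the Royal Statistical Society B} 53, 597--610.

Rosenbaum, P. R. and Rubin, D. B. (1983). The central role of the propensity score in observational studies for causal effects. \emph{Biometrika} 70, 41--55.

S\"avje, F. (2022). On the inconsistency of matching without replacement. \emph{Biometrika} 109, 551--558.

Schrijver, A. (2003). \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer.

Shapley, L. S. and Shubik, M. (1971). The assignment game I: the core. \emph{International Journal of Game Theory} 1, 111--130.

\endgroup
\end{document}
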